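# A classification of Newton maps without postcritical finiteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lodge, Mikulich and Schleicher classified the postcritically finite Newton maps. We remove the finiteness assumption. After the standard normalization in the basins of the roots, Newton maps of any degree are classified by a tower of plane graphs satisfying four explicit axioms, together with an arbitrary point of a polynomial connectedness locus. The uniqueness half is the rigidity theorem of Drach and Schleicher. We prove the existence half. The main tool is a degree argument showing that straightening is surjective, up to quasiconformal conjugacy, even where it is discontinuous.

## 1. Introduction

Let $f=N_p=z-p/p'$ be a Newton map of degree $d\ge3$. It is *attracting-critically-finite* (acf) if every critical point in the basin of a root has finite orbit. This is only a normalization: every Newton map of a polynomial is quasiconformally (qc) conjugate to an acf one near the complement of its root basins [DLSS, Prop. 2.8]. The other critical orbits are unrestricted. They may be recurrent, and $f$ may have parabolic, Siegel or Cremer cycles or be infinitely renormalizable.

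For an acf map, the roots are simple and $f$ is conformally conjugate to a power map on each immediate basin. The internal rays of these basins that land at $\infty$ are exactly the fixed ones [DLSS, §2]. They form the *channel diagram* $\Delta$. The *Newton graph* $\Delta_n$ is the component of $f^{-n}(\Delta)$ containing $\Delta$.

### Previous results

- Lodge, Mikulich and Schleicher [LMS] classified postcritically finite Newton maps by extended Newton graphs, building on the postcritically fixed case [DMRS]. This covers countably many maps.
- Drach and Schleicher [DS] proved that any acf map is determined by its Newton graphs and its renormalizations. See also Roesch, Yin and Zeng [RYZ] for the non-renormalizable case. These theorems do not say which graphs and renormalizations occur.
- The one-dimensional parameter space for $d=3$ was described by Tan [T] and by Roesch, Wang and Yin [RWY].
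- For polynomials, Shen and Wang [SW] proved that every primitive hyperbolic postcritically finite map can be tuned arbitrarily, as conjectured by Inou and Kiwi [IK]. See also [W].

### New results

Section 3 defines *admissible towers* $G=(G_0\subset G_1\subset\cdots)$ by four combinatorial axioms. A tower determines a finite mapping scheme $T_G$, possibly empty, with polynomial connectedness locus $\mathcal C(T_G)$. A Newton map whose Newton graphs realize $G$ has a straightening $\chi(f)\in\mathcal C(T_G)$ (Section 5).

**Theorem A.** *Let $d\ge3$.*

1. *The Newton graphs of an acf Newton map of degree $d$ form an admissible tower.*
2. *For every admissible tower $G$ of degree $d$ and every $P\in\mathcal C(T_G)$, there is an acf Newton map $f$ realizing $G$ with $\chi(f)=P$.*
3. *Two such maps are affinely conjugate.*

*Hence there is a bijection*
$$\{\text{acf Newton maps of degree }d\}/\text{affine conjugacy}\ \longleftrightarrow\ \bigsqcup_{[G]}\mathcal C(T_G)/\operatorname{Aut}G,$$
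*where $[G]$ runs over isomorphism classes of admissible towers and each $\operatorname{Aut}G$ is finite cyclic.*

Part 1 follows quickly from [DLSS], and part 3 is [DS]. **The new statement is part 2**, and with it the classification. Its proof does not use [LMS]. It uses a second new result, Theorem B in Section 7, on general families of polynomial-like maps.

**Corollary C.** *The postcritically finite Newton maps correspond to the pairs $(G,P)$ in which $P$ is postcritically finite and all critical ends of $G$ are eventually periodic.*

**Corollary D.** *Every polynomial of degree $D\ge2$ with connected Julia set is hybrid equivalent to a polynomial-like restriction of $N_p^2$ for some $p$ of degree $D+1$. The degree $D+1$ cannot be lowered.*

## 2. Background

A *scheme* is a finite set $T$ with maps $\sigma:T\to T$ and $\delta:T\to\{2,3,\dots\}$. A *polynomial-like map over $T$* is a system of proper holomorphic maps $g_\varepsilon:U_\varepsilon\to V_{\sigma\varepsilon}$ of degree $\delta(\varepsilon)$ between discs, with $\overline{U_\varepsilon}\subset V_\varepsilon$. Write $K_\varepsilon\subset U_\varepsilon$ for the non-escaping set.

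We call $g$ *connected* if no critical point escapes. Each $K_\varepsilon$ is then a full continuum. We call $g$ a *centre* if each $g_\varepsilon$ has a single critical point and maps it to that of $g_{\sigma\varepsilon}$. The set $\mathcal C(T)$ consists of the systems of monic centred polynomials over $T$ with bounded critical orbits. If $T=\emptyset$, it is one point.

A *marking* of a connected $g$ is a homotopy class of systems consisting of points $x_\varepsilon\in U_\varepsilon\setminus K_\varepsilon$ and paths $\gamma_\varepsilon$ in $V_{\sigma\varepsilon}\setminus K_{\sigma\varepsilon}$ from $x_{\sigma\varepsilon}$ to $g_\varepsilon(x_\varepsilon)$. Shrinking or enlarging the domains does not change the set of markings.

For $P\in\mathcal C(T)$, logarithmic Böttcher coordinates show that each marking is carried by exactly one invariant system of external rays. So these are the external markings of [IK]. We always mark $P$ by the rays of angle $0$.

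We quote the following results.

**(Q1)** [DMRS], [DLSS, Thm. 2.12, Cor. 3.2, Lemma 3.4]. Let $f$ be acf. For large $n$, the graph $\Delta_n$ contains all poles and $\Delta_n\setminus\{\infty\}$ is connected. No point lies, for every $n$, in a face of $\Delta_n$ incident with $\infty$.

**(Q2)** (Head; see [DLSS, Prop. 2.1].) A rational map of degree $d$ that fixes $\infty$ and has $d$ finite superattracting fixed points is a Newton map.

**(Q3)** (Thurston [DH2], [BCT].) A marked postcritically finite branched covering with hyperbolic orbifold is equivalent to a rational map unless some irreducible multicurve has a Thurston matrix of spectral radius at least $1$. The orbifold is hyperbolic if there are three fixed critical points.

**(Q4)** [DH1], [IK, Thm. A]. A marked connected polynomial-like map over $T$ is hybrid conjugate, respecting markings, to exactly one $P\in\mathcal C(T)$.

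**(Q5)** [DS, Thm. B]. Two acf Newton maps with the same Newton graphs are affinely conjugate if both are non-renormalizable, or if there is a bijection between their domains of renormalization that respects the hybrid classes and combinatorial positions of the little Julia sets.

## 3. Towers

A *tower of degree $d$* is a sequence $G_0\subset G_1\subset\cdots$ of finite connected graphs in the oriented sphere, each a subgraph of the next, with a map $F$ of their union. The map sends vertices to vertices and edges homeomorphically to edges, and $F(G_{n+1})\subset G_n$. We require three axioms.

**(T1)** Each vertex $v$ has a degree $\deg v\ge1$. Whenever $v\in G_{n+1}$, the cyclically ordered edges of $G_{n+1}$ at $v$ wind exactly $\deg v$ times around those of $G_n$ at $F(v)$.

**(T2)** The vertices of $G_0$ are $\infty$ and the *roots* $\xi_1,\dots,\xi_d$. Each edge of $G_0$ joins $\infty$ to a root, and $F$ maps each vertex and edge of $G_0$ to itself. We have $\deg\infty=1$, and $\deg\xi_i$ is one more than the valence of $\xi_i$ in $G_0$. Each corner of $G_0$ at a root is entered by an edge of $G_1$ not in $G_0$.

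By (T1), all edges at $\infty$ belong to $G_0$. Let $H_n$ be $G_n$ with $\infty$ and these open edges removed.

**(T3)** There is $N$ such that for $n\ge N$, the graph $H_n$ is connected and each edge of $G_n$ has exactly $d$ preimages in $G_{n+1}$.

By (T1), the boundary of a face $Q$ of $G_{n+1}$ winds some number $\deg Q$ of times around that of a face $F(Q)$ of $G_n$. Extend $F|G_{n+1}$ over each face by a map modelled on $z^{\deg Q}$. This gives a branched covering $\Phi$ of the sphere.

For $n\ge N$ it has degree $d$, and counting edges gives $\Phi^{-1}(G_k)=G_{k+1}$ for $N\le k\le n$. So above level $N$, the map $F$ respects inclusion of faces, and Riemann–Hurwitz gives
$$\sum_{v}(\deg v-1)+\sum_{Q}(\deg Q-1)=2d-2$$
at each level. Likewise, $\deg Q-1$ equals the corresponding sum over the vertices and faces of the next level inside $Q$.

An *end* $\varepsilon$ is a nested sequence of faces $Q_n(\varepsilon)$ of the graphs $G_n$. Define $F\varepsilon$ by $Q_n(F\varepsilon)=F(Q_{n+1}(\varepsilon))$ for $n\ge N$. Put $\deg\varepsilon=\lim\deg Q_n(\varepsilon)$. Vertices and ends of degree at least $2$ are *critical*, and there are finitely many of them. The tower is *admissible* if it also satisfies:

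**(T4)** For each critical end $\varepsilon$ and each $k\ge0$, some face $Q_n(F^k\varepsilon)$ is not incident with $\infty$.

Let $T=T_G$ be the set of critical ends whose orbit contains a periodic critical end. For $\varepsilon\in T$, let $k(\varepsilon)\ge1$ be least such that $\sigma\varepsilon:=F^{k(\varepsilon)}\varepsilon$ is critical. Put $\delta(\varepsilon)=\deg\varepsilon$. This is the scheme of $G$.

An acf map $f$ *realizes $G$ to level $n$* if we are given an orientation-preserving isomorphism of plane graphs $G_n\to\Delta_n$ that takes $G_k$ to $\Delta_k$ for $k\le n$ and conjugates $F$ to $f$ on vertices and edges. It *realizes $G$* if this holds compatibly for all $n$. Isomorphisms of towers are defined in the same way. The group $\operatorname{Aut}G$ acts freely on the cyclically ordered edges at $\infty$, so it is finite cyclic.

We normalize realizations by $\xi_1=0$ and $\xi_2=1$. The isomorphism is then determined by $f$, because an orientation-preserving automorphism of a connected plane graph that fixes three vertices is trivial. We use the same names for corresponding vertices and faces.

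**Proof of Theorem A(1).** Axioms (T1) and (T2) are clear in Böttcher coordinates. Every component of $f^{-1}(\Delta_n)$ contains a preimage of $\infty$. So (Q1) gives $f^{-1}(\Delta_n)=\Delta_{n+1}$ for large $n$, and (T3) follows.

The faces of a critical end $\varepsilon$ contain a common critical point $c$. Then $f^k(c)\in Q_n(F^k\varepsilon)$ for all $n$, and the last statement of (Q1) gives (T4). ∎

## 4. Compactness and stability

Convergence $f_j\to f$ of Newton maps will mean that the $d$ roots converge to distinct points. For related perturbation results, see [GN].

Let $\hat H_n(f)$ be the union of $H_n(f)$ and the faces of $\Delta_n$ not incident with $\infty$. These faces are the bounded complementary components of $H_n(f)$.

**Lemma 1.** *Fix $n$.*

(a) *Any sequence of acf maps $f_j$ of degree $d$, with roots at $0$ and $1$ and with $H_n(f_j)$ connected, has a convergent subsequence.*

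(b) *If acf maps $f_j$ converge, the sets $\hat H_n(f_j)$ are uniformly bounded.*

*Proof.* Suppose $z\in H_n(f)$ is not a root. Then $z\notin\Delta$, while $w=f^n(z)\in\Delta$. If $w$ is interior to an edge, let $z'$ be the point of that edge with $f^n(z')=w$. Thus $z'\ne z$.

The hyperbolic distance from $r$ to $r^\kappa$ in $\mathbb D$ is at most $\log\kappa$. So the distance from $z'$ to $w$ in their immediate basin is at most $n\log d$. If $\eta$ is a root outside that basin, Koebe's theorem bounds the hyperbolic density at $\zeta$ below by $1/(2|\zeta-\eta|)$. Therefore
$$d^{-2n}\le\frac{|z'-\eta|}{|w-\eta|}\le d^{2n}.\tag{1}$$

(a) Otherwise the ratio of the largest to the smallest distance between roots is unbounded. After passing to a subsequence and changing affine coordinates, $k$ roots tend to $0$ and the others to $\infty$, where $2\le k<d$. Then $f_j\to(1-1/k)z$ locally uniformly on $\mathbb C^*$.

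The connected graph $H_n(f_j)$ contains all the roots, so it contains a point $z_j$ of modulus $1$. Apply (1) with a root $\eta_j\to0$, which is possible because $k\ge2$. The points $z_j'$ stay in a compact subset of $\mathbb C^*$. But $f_j^n$ is injective on any such set for large $j$, contradicting $z_j'\ne z_j$.

(b) If $z_j\in H_n(f_j)$ tends to $\infty$, then so does $w_j$, and by (1) so does $z_j'$. The maps $f_j^n$ are injective on a fixed neighbourhood of $\infty$, giving the same contradiction. ∎

Let $B_0$ be the union of the closed Böttcher discs of radius $1/2$ about the roots. Let $B_n$ be the union of the components of $f^{-n}(B_0)$ that meet $\Delta_n$. These are closed discs centred at the vertices that eventually map to roots, and $\Delta_n$ meets them in radii.

**Lemma 2.** *If acf maps $f_j$ converge to $f$, then $f$ is acf. Suppose also:*

**(S)** *For each $k$, the finite points of $f_j^k(\operatorname{Crit}f_j)$ are bounded independently of $j$.*

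*Then for each $n$ and all large $j$, the map $f_j$ realizes the tower of $f$ to level $n$. The edges of $\Delta_n(f_j)$ and the circles $\partial B_n(f_j)$ converge uniformly to those of $f$.*

*Proof.* Let critical points $c_j$ converge to $c$. If $f^k(c)$ lies in an immediate root basin, so does $f_j^k(c_j)$ for large $j$. The latter point has finite orbit, so it is the root. Hence $f^k(c)$ is a root too. This shows that $f$ is acf and that the local degrees at the roots are eventually constant. Similarly, (S) shows that $f^k(c)=\infty$ implies $f_j^k(c_j)=\infty$ for large $j$.

Suitably chosen inverse Böttcher maps converge locally uniformly on $\mathbb D$. So each fixed ray converges up to and including a fundamental segment near $\infty$. The rest of the ray is obtained by iterating the uniformly contracting inverse branch at $\infty$. Thus the edges of $\Delta(f_j)$ converge uniformly.

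About each fixed point $y$ of $f$, choose a disc $D$ whose closure contains no critical value of $f^n$ other than $y$. At a root, take the Böttcher disc of radius $3/4$. By the first paragraph, the only possible critical value of $f_j^n$ in $D$ is the nearby fixed point. So on each component of the preimage of $D$, the map $f_j^n$ is a power map in converging coordinates.

Near the rest of $\Delta$ there are no critical values, and the inverse branches converge. Hence $f_j^{-n}(\Delta(f_j))$ converges edge by edge to $f^{-n}(\Delta(f))$, with the same incidences, cyclic orders and dynamics. The circles converge for the same reason. ∎

## 5. The straightening map

Fix an admissible tower $G$. Let $\hat T$ be the finite union of the orbits of the ends in $T$. Choose $n_0>N$ so that:

- all critical vertices lie in $G_{n_0}$;
- distinct ends that are critical or in $\hat T$ have distinct faces at level $n_0$;
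- $\deg Q_n(\varepsilon)=\deg\varepsilon$ for all ends $\varepsilon$ and all $n\ge n_0$;
- $Q_{n_0}(\varepsilon)$ is not incident with $\infty$ for $\varepsilon\in\hat T$.

Put $n_1=2n_0+\max k(\varepsilon)$, the maximum being $0$ if $T=\emptyset$. Let $f$ realize $G$ to level $n_1$ at least.

For $\varepsilon\in T$, let $W_n(\varepsilon)=Q_n(\varepsilon)\setminus B_n$. This is the face with some corners cut off, so it is a disc. At the realized levels,
$$\overline{W_{n+n_0}(\varepsilon)}\subset Q_n(\varepsilon).\tag{2}$$
Indeed, $f^n$ maps any point of $\partial Q_{n+n_0}(\varepsilon)\cap\Delta_n$ into $\partial Q_{n_0}(F^n\varepsilon)\cap\Delta$, which contains only roots. Such a point is therefore interior to $B_{n+n_0}$.

For $n_0\le n\le n_1-n_0$, let $\omega_{n,\varepsilon}$ be the continuous function that is $0$ on $\overline{W_{n+n_0}(\varepsilon)}$, is $1$ off $Q_n(\varepsilon)$, and is harmonic elsewhere. The set $A_n=\{0<\omega_{n,\varepsilon}<1\}$ is an annulus. Its core curve bounds the disc $V_n(\varepsilon)=\{\omega_{n,\varepsilon}<1/2\}$. With $k=k(\varepsilon)$, put
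$$V_\varepsilon=V_{n_0}(\varepsilon),\qquad U_\varepsilon=V_{n_0+k}(\varepsilon),\qquad W^\varepsilon=W_{2n_0+k}(\varepsilon),\qquad g_\varepsilon=f^k|U_\varepsilon.$$
Note that $\overline{W^\varepsilon}\subset U_\varepsilon$.

**Lemma 3.**

(a) *The system $g_f=(g_\varepsilon)$ is polynomial-like over $T$. The critical points of $g_\varepsilon$ are those of $f$ in $Q_{n_0}(\varepsilon)$.*

(b) *If $g_f$ is connected, then $K_\varepsilon\subset W^\varepsilon$. If $f$ realizes all of $G$, then $g_f$ is connected.*

(c) *Under the convergence of Lemma 2, normalized Riemann maps $\mathbb D\to V_\varepsilon$ converge on a disc larger than $\mathbb D$.*

*Proof.* (a) On $A_{n+1}$, the function $\omega_{n+1,\varepsilon}-\omega_{n,\varepsilon}$ is superharmonic with nonnegative boundary values. By (T2), every corner of $\Delta_n$ at a preimage of a root is subdivided at the next level. So $Q_{n+1}(\varepsilon)\ne Q_n(\varepsilon)$, and the function is strictly positive on $A_{n+1}$. Hence $\overline{V_{n+1}(\varepsilon)}\subset V_n(\varepsilon)$.

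The map $f^k:Q_{n_0+k}(\varepsilon)\to Q_{n_0}(\sigma\varepsilon)$ has degree $\delta(\varepsilon)$, and only its first step is branched. Its restriction to $Q_{2n_0+k}(\varepsilon)$ has the same degree. So the full preimage of $W_{2n_0}(\sigma\varepsilon)$ under this map is $W^\varepsilon$.

It follows that $\omega_{n_0+k,\varepsilon}=\omega_{n_0,\sigma\varepsilon}\circ f^k$ on $Q_{n_0+k}(\varepsilon)$. Thus $g_\varepsilon:U_\varepsilon\to V_{\sigma\varepsilon}$ is proper of degree $\delta(\varepsilon)$. Riemann–Hurwitz gives the statement about critical points.

(b) The continuum $K_\varepsilon$ misses the root basins and the iterated preimages of $\infty$, so it misses every $\Delta_n\cup B_n$. It contains the critical points of $g_\varepsilon$, which lie in $Q_{2n_0+k}(\varepsilon)$. Hence $K_\varepsilon\subset W^\varepsilon$.

If $f$ realizes $G$, these critical points lie in every $Q_n(\varepsilon)$, since those faces have equal degrees for $n\ge n_0$. They are not in root basins, for otherwise they would be vertices. So their $j$-th images under $g_f$ lie in $W^{\sigma^j\varepsilon}$ for all $j$.

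(c) The curves bounding $Q_{n_0}(\varepsilon)$ and $W_{2n_0}(\varepsilon)$ converge uniformly. So the annuli $A_{n_0}$ converge in the sense of Carathéodory, and their uniformizing maps converge. The Riemann maps of the discs bounded by the core curves then converge, and they extend by Schwarz reflection. ∎

We mark $g_f$ combinatorially. The plane graph $Y=\Delta_{n_1}\cup\partial B_{2n_0}$ is determined up to isomorphism by $G$: one draws a small circle about each vertex of $G_{2n_0}$ that eventually maps to a root.

Choose, once and for all, a vertex $x_\varepsilon\in\partial W^\varepsilon$ that eventually maps to $\infty$. Choose a path $\gamma_\varepsilon$ from $x_{\sigma\varepsilon}$ to $g_\varepsilon(x_\varepsilon)$ in the connected graph $Y\cap\overline{W_{2n_0}(\sigma\varepsilon)}$. This marks $g_f$ whenever it is connected, and the marking varies continuously under the convergence of Lemma 2. **Define $\chi(f)\in\mathcal C(T)$ by (Q4).**

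For realizations of $G$, the difference between two such markings is measured by winding numbers of closed paths of $Y$ around the sets $K_\varepsilon$. These numbers depend only on $G$. So changing the marking changes $\chi$ by fixed rotations of the planes. In particular, $\operatorname{Aut}G$ acts on $\mathcal C(T)$ by permuting and rotating the planes, and $\chi$ is equivariant.

**Lemma 4.** *Let $f$ realize $G$ to level $n$, where $n_1\le n\le\infty$. Suppose $g_f$ is qc conjugate to $P\in\mathcal C(T)$, respecting markings. Then some $\tilde f$ realizes $G$ to level $n$ and has $\chi(\tilde f)=P$.*

*Proof.* Let $\psi$ be the conjugacy. Its Beltrami coefficient on $K=\bigcup K_\varepsilon$ is invariant under $g_f$, which is the first return map of $f$ to $K$. Pull it back by the first entry map to $K$ and extend by zero. The result is $f$-invariant. Let $h$ integrate it, fixing $0,1,\infty$.

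By (Q2), $\tilde f=hfh^{-1}$ is an acf Newton map. Since $h$ is conformal on the root basins, it carries the Newton graphs, the sets $W^\varepsilon$ and the marking of $f$ to those of $\tilde f$. By Lemma 3(b), $g_{\tilde f}$ is connected with non-escaping set $h(K)$. The map $\psi h^{-1}$ is the required hybrid conjugacy. ∎

## 6. Postcritically finite approximation

**Proposition 5.** *For each $n\ge n_1$ there is a Newton map $f_*$ realizing $G$ to level $n$, such that $g_{f_*}$ is a centre and all other critical points of $f_*$ eventually map to fixed points.*

*Proof.* **Step 1: a topological model.** Choose points $o_\varepsilon\in Q_n(\varepsilon)$ for $\varepsilon\in\hat T$. Extend $F:G_n\to G_{n-1}$ to a branched covering $\Phi$ with at most one critical point in each face. Arrange that $\Phi(o_\varepsilon)=o_{F\varepsilon}$, with local degree $\deg\varepsilon$.

For any such $\Phi$, each face of $G_{n-1}$ contains infinitely many iterated preimages of $\infty$. To see this, take a corner of the face at a preimage of a root. For each $m\ge n$, it contains a corner of $\Phi^{-m}(G_0)$. By (T2), that corner is entered by an edge which $\Phi^m$ maps to an edge of $G_1$ not in $G_0$. The far endpoint of this edge lies in the face and reaches $\infty$ in exactly $m+1$ steps.

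Now treat in turn the critical points $c$ in the faces $Q=Q_n(\varepsilon)$ with $\varepsilon\notin T$. If $c$ already lands on a vertex of $G_0$, do nothing. Otherwise, choose an iterated preimage $y\in F(Q)$ of $\infty$ outside the orbits of the points already treated. Let $Z$ be the finite union of those orbits and the orbit of $y$.

Neither $y$ nor $\Phi(c)$ lies in $\Phi(Z)$. Postcompose $\Phi|Q$ with a compactly supported homeomorphism of $F(Q)$ that fixes $\Phi(Z\cap Q)$ and sends $\Phi(c)$ to $y$. This leaves $\Phi$ unchanged on $Z$, on $G_n$ and at the points $o_\varepsilon$, and makes $c$ land on $\infty$. After finitely many steps, $\Phi$ is postcritically finite.

For $m\ge n$, put $\Gamma_m=\Phi^{-(m-n)}(G_n)$. Each face of $G_n$ has at most one critical point. So by induction all faces of $\Gamma_m$ are discs, and $\Gamma_m$ is connected.

Fix $m$ so that every critical point other than the $o_\varepsilon$ is a vertex of $\Gamma_m$. Let $X$ consist of the vertices of $\Gamma_m$ and the points $o_\varepsilon$. Let $H$ be $\Gamma_m$ with $\infty$ and its open edges removed. By (T3), $H$ is connected.

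*Each component of $S^2\setminus H$ is a disc containing at most one point of $X$.* This follows from the choice of $n_0$: the $o_\varepsilon$ lie in distinct faces, none of which is incident with $\infty$. Hence every essential curve in $S^2\setminus X$ meets $H$.

**Step 2: there is no obstruction.** We use the counting argument of Pilgrim and Tan [PT], which was applied to Newton maps in [DMRS] and [LMS].

Suppose $\Pi$ is an irreducible obstruction, with Thurston matrix $A$. Let $w(\gamma)$ be the minimal number of intersections with $G_0$ in the isotopy class of $\gamma$, and choose representatives attaining it. Let $C_{\gamma\gamma'}$ be the number of components of $\Phi^{-1}(\gamma)$ isotopic to $\gamma'$. Then $A\le C$. Since $\Phi|G_0$ is a homeomorphism, $Cw\le w$.

If $w=0$ on $\Pi$, take an essential component of $\Phi^{-m}(\gamma)$ with $\gamma\in\Pi$. It misses $\Gamma_m$, a contradiction.

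If $w\ne0$, the Perron–Frobenius theorem shows that $C$ has spectral radius at most $1$. Hence $A=C$ is a cyclic permutation matrix and $w$ is constant. For $\gamma\in\Pi$, some component $\gamma'$ of $\Phi^{-m}(\gamma)$ is therefore isotopic to a member of $\Pi$ and maps with degree one. Thus
$$\#\big(\gamma'\cap\Phi^{-m}(G_0)\big)=w(\gamma)=w(\gamma')\le\#(\gamma'\cap G_0).$$
So $\gamma'$ meets $\Gamma_m$ only in open edges of $G_0$. It misses $H$, again a contradiction.

By (Q3), there are a rational map $f_*$ and homeomorphisms $\phi_k$ with $f_*\phi_{k+1}=\phi_k\Phi$, where $\phi_{k+1}$ is isotopic to $\phi_k$ relative to $\Phi^{-k}(X)$. Normalize so that $\xi_1,\xi_2,\infty$ go to $0,1,\infty$. By (Q2), $f_*$ is a Newton map. Put $X_*=\phi_0(X)$.

**Step 3: the channel diagram.** Let $e$ be an edge of $G_0$. We show that $\phi_0(e)$ is homotopic relative to $X_*$ to a fixed ray.

Homotope it to a concatenation of three pieces: an initial segment of an internal ray, a smooth path in $\widehat{\mathbb C}\setminus X_*$, and a path to $\infty$ in a small linearizing disc $O$. Its lift under $f_*^k$ ending at $\infty$ is homotopic to $\phi_k(e)$, and hence to $\phi_0(e)$.

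By the Schwarz lemma, the lifted middle pieces have bounded hyperbolic length in $\widehat{\mathbb C}\setminus X_*$. One endpoint tends to the puncture $\infty$, so the whole piece does. The lifts therefore consist of internal ray segments whose tips tend to $\infty$, followed by paths in $O$.

The boundary of the immediate basin is locally connected [M, §19]. So a subsequence of these segments converges uniformly to a ray landing at $\infty$, which is a fixed ray. Sliding along a short equipotential arc in $O$ gives the required homotopy.

By (T2), both discs bounded by two edges of $G_0$ with the same endpoints contain vertices of $G_1$. So the edges of $G_0$ are pairwise non-homotopic. At each root there are as many edges as fixed rays. Homotopic systems of disjoint, pairwise non-homotopic arcs are ambient isotopic [FM, §§1.2, 2.3]. After an isotopy, lifted to all the $\phi_k$, we may therefore assume $\phi_0(G_0)=\Delta$.

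**Step 4: the higher graphs.** By (T1), $G_k$ is a component of $\Phi^{-k}(G_0)$ for $k\le n$. Hence $\phi_k(G_k)=\Delta_k$. It remains to check that $\phi_{k+1}(e)=\phi_k(e)$ for each edge $e$ of $G_k$.

For $k=0$, both arcs are the unique lift of $\phi_0(e)$ ending at $\infty$. For general $k$, both are then lifts of the same fixed ray under $f_*^k$, and they are isotopic relative to $f_*^{-k}(X_*)$. If they were distinct, they would bound a disc missing $f_*^{-k}(X_*)$. But the image of that disc under $f_*^k$ contains the complement of the ray, and so contains a root. This is impossible.

Thus $\phi_n$ realizes $G$ to level $n$. For $\varepsilon\in T$, the point $\phi_n(o_\varepsilon)$ lies in $Q_n(\varepsilon)$ and outside the root basins, hence in $W^\varepsilon$. So $g_{f_*}$ is a centre. ∎

## 7. Surjectivity of straightening

For quadratic-like families, Douady and Hubbard [DH1] prove surjectivity of straightening using its continuity. Continuity fails in higher degree [DH1], [I]. We replace straightening by continuous approximations, obtained by damping the Beltrami coefficient.

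Let $T$ be a nonempty scheme, let $q=\sum(\delta(\varepsilon)-1)$, and let $\Lambda_0\subset\mathbb C^{r+q}$ be open, with $r\ge0$. Let $(g_\lambda)_{\lambda\in\Lambda_0}$ be polynomial-like maps over $T$ with continuously varying domains. Assume:

- the Riemann maps $\mathbb D\to V_{\lambda,\varepsilon}$ can be chosen univalent on a larger disc and continuous in $\lambda$;
- $g_{\lambda,\varepsilon}(z)$ is holomorphic in $(\lambda,z)$ for $z$ near $\overline{U_{\lambda,\varepsilon}}$, with no critical point on the boundary;
- the critical points, with multiplicity, are holomorphic functions $c_{\varepsilon,i}(\lambda)$, $1\le i<\delta(\varepsilon)$.

**Theorem B.** *Let $E:\Lambda_0\to\mathbb C^r$ be holomorphic. Suppose that*
$$M=\{\lambda:E(\lambda)=0,\ g_\lambda\text{ is connected}\}$$
*is compact, contains a centre, and carries continuously varying markings $(x_\varepsilon,\gamma_\varepsilon)$. Then for every $P\in\mathcal C(T)$ there is $\lambda\in M$ such that $g_\lambda$ is qc conjugate to $P$, respecting markings.*

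*Proof.* **Step 1: a quasiregular extension.** This is the construction of [DH1], adapted to the marking. It uses only continuity in $\lambda$.

Extend the points $x_\varepsilon$ continuously to a neighbourhood of $M$. Use Riemann maps to arrange $V_\varepsilon=\mathbb D$, $c_{\varepsilon,1}=0$ and $x_\varepsilon>0$. Write $\delta=\delta(\varepsilon)$.

For $\lambda\in M$, the function $g_\varepsilon(z)/z^\delta$ has a logarithm $L_\varepsilon$ on $\overline{U_\varepsilon}\setminus K_\varepsilon$. Choose its branch by
$$L_\varepsilon(x_\varepsilon)+\delta\log x_\varepsilon=\log x_{\sigma\varepsilon}+\int_{\gamma_\varepsilon}\frac{dz}{z},\tag{3}$$
using real logarithms of the points $x_\varepsilon$ and $x_{\sigma\varepsilon}$.

The branches on $\partial U_\varepsilon$ form a covering space of the parameter space, so this choice extends continuously to a neighbourhood of $M$. Fix a bounded open set $\Lambda\supset M$ whose closure lies in that neighbourhood.

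Given $R>1$, extend $g_\varepsilon$ to $\hat g_\varepsilon:\mathbb C\to\mathbb C$ as follows. For $|z|\ge1$, put $\hat g_\varepsilon(z)=R^{\delta-1}z^\delta$. Let $\alpha:\{\varrho\le|z|\le1\}\to\overline{\mathbb D}\setminus U_\varepsilon$ be conformal with $\alpha(1)=1$. Write $\alpha(e^{i\vartheta})=e^{iv(\vartheta)}$ and $g_\varepsilon(\alpha(\varrho e^{i\vartheta}))=e^{iu(\vartheta)}$. For $0\le s\le1$, put
$$\hat g_\varepsilon\big(\alpha(\varrho^{1-s}e^{i\vartheta})\big)=R^{(\delta-1)s}\exp\big(i[(1-s)u(\vartheta)+s\delta v(\vartheta)]\big).$$
Fix the multiple of $2\pi$ in $u$ by requiring that $L_\varepsilon$ continue to the real logarithm of $\hat g_\varepsilon(z)/z^\delta$ on $|z|\ge1$.

Since $u',v'>0$, this is a smooth covering of annuli. By reflection, it depends continuously on $\lambda$ in $C^1$. So $\hat g_\lambda$ is quasiregular, uniformly on $\overline\Lambda$. Every orbit visits the open annuli $\mathbb D\setminus\overline{U_\varepsilon}$ at most once.

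Call a system of qc maps *normalized* if each fixes $0$, is conformal on $|z|>1$, and equals $Rz+O(1)$ at $\infty$.

*Claim: for $\lambda\in M$, a normalized conjugacy $\psi$ from $\hat g_\lambda$ to a system of monic polynomials respects markings.*

Move each $x_\varepsilon$ to $2$ in $\mathbb C\setminus K_\varepsilon$ with zero total change of argument, dragging the ends of the paths along. Relation (3) persists. At the end $L_\varepsilon(x_\varepsilon)$ is real, so $\gamma_\varepsilon$ is homotopic to a segment of $(1,\infty)$. Since $\psi(z/R)$ is the inverse Böttcher map, $\psi$ sends $(1,\infty)$ into the ray of angle $0$. This proves the claim.

**Step 2: damped straightening.** Let $\mu_\lambda$ be the $\hat g_\lambda$-invariant Beltrami coefficient that vanishes on $|z|>1$ and on the non-escaping set. Its norm is bounded away from $1$ on $\overline\Lambda$. Let $\tau(z)\in\{0,1,\dots,\infty\}$ be the first time the orbit of $z$ lies outside the domains $U_\varepsilon$. For $0<t<1$, put
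$$\nu=t^{\tau}\mu_\lambda,\qquad \nu'=\hat g_\lambda^{*}\nu=t^{\max(\tau-1,0)}\mu_\lambda.$$
Then
$$\|\nu-\nu'\|_\infty\le1-t.\tag{4}$$

For fixed $t$, both coefficients converge almost everywhere when $\lambda_j\to\lambda$. This is clear at escaping points whose orbits avoid the boundary curves. At a point that does not escape for $\lambda$, the escape time for $\lambda_j$ tends to $\infty$, so the damping factor tends to $0$. Therefore the normalized solutions $\phi,\phi'$ of the Beltrami equations for $\nu,\nu'$ depend continuously on $\lambda$.

Each map $\phi_{\sigma\varepsilon}\circ\hat g_\varepsilon\circ(\phi'_\varepsilon)^{-1}$ is a monic polynomial with labelled critical points, the first of which is $0$. Identify such systems with $\mathbb C^q$ by recording the other critical points and the values at $0$. We obtain a continuous map
$$\chi_t:\overline\Lambda\to\mathbb C^q,\qquad \chi_t(\lambda)=\Big(\big(\phi'_\varepsilon(c_{\varepsilon,i})\big)_{i\ge2},\ \phi_{\sigma\varepsilon}(g_\varepsilon(0))\Big)_{\varepsilon\in T}.$$
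It has the following limit property.

**(L)** *If $t_j\to1$, $\lambda_j\to\lambda$ and $\chi_{t_j}(\lambda_j)\to P'$, then there is a normalized qc conjugacy from $\hat g_\lambda$ to $P'$.*

Indeed, the maps $\phi_j,\phi_j'$ are uniformly qc, so they converge along a subsequence. By (4), the dilatation of $\phi'_j\phi_j^{-1}$ tends to $1$. The two normalized limits therefore coincide, which proves (L).

**Step 3: control on the boundary.** Translate the planes of $P$ and label its critical points so that $P\in\mathbb C^q$. Let $I\subset\mathbb C^q$ be the segment from $0$ to $P$. The escape rates (values of the Green function) of the critical points of systems in $I$ are bounded by some $b$.

The compact set $\partial\Lambda\cap\{E=0\}$ misses $M$. So there is $\ell$, independent of $R$, such that at each of its parameters some critical orbit leaves $\mathbb D$ within $\ell$ steps.

Under a normalized conjugacy, a point with $|z|\ge1$ has escape rate $\log|Rz|$. That critical point therefore has escape rate at least $(\max\delta)^{-\ell}\log R$. Fix $R$ so large that this exceeds $b$. By (L) and compactness, for all $t$ close to $1$,
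$$(E,\chi_t)(\partial\Lambda)\cap(\{0\}\times I)=\emptyset.$$
Hence the Brouwer degrees of $(E,\chi_t)$ on $\Lambda$ over $(0,0)$ and over $(0,P)$ are equal.

**Step 4: the degree is positive.** Replace $\nu,\nu'$ by $s\nu,s\nu'$ in the formula for $\chi_t$, where $0\le s\le1$. Throughout this homotopy, the zeros of $(E,\chi_t)$ are exactly the centres in $M$, because $\phi$ and $\phi'$ are homeomorphisms fixing $0$.

At $s=0$, each coordinate is a nonvanishing continuous function times the corresponding coordinate of
$$\lambda\mapsto\big(E,\ c_{\varepsilon,i}-c_{\varepsilon,1},\ g_\varepsilon(c_{\varepsilon,1})-c_{\sigma\varepsilon,1}\big),$$
written in the original dynamical coordinates. This is a holomorphic map $\Lambda\to\mathbb C^{r+q}$. Its zero set is nonempty, compact and analytic, hence finite. Every local degree is positive, and nonvanishing factors do not change local degrees. So the total degree is positive.

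For all $t$ near $1$, there is therefore $\lambda_t\in\Lambda$ with $E(\lambda_t)=0$ and $\chi_t(\lambda_t)=P$. Let $\lambda$ be a limit point as $t\to1$. By (L), $\hat g_\lambda$ is conjugate to $P$, so $\lambda\in M$. By the claim in Step 1, the conjugacy respects markings. ∎

## 8. Proof of the classification

**Proposition 6.** *For each $n\ge n_1$ and each $P\in\mathcal C(T)$, there is an acf map $f_n$ realizing $G$ to level $n$, with $g_{f_n}$ connected and $\chi(f_n)=P$.*

*Proof.* Take $f_*=N_{p_*}$ from Proposition 5. If $T=\emptyset$, we are done. Otherwise, choose $m\ge n$ so that all eventually fixed critical points of $f_*$ are vertices of $\Delta_m(f_*)$.

For $\lambda=(c_1,\dots,c_{d-2})\in\mathbb C^{d-2}$, define $p_\lambda$ by
$$p_\lambda''=d(d-1)\prod(z-c_i),\qquad p_\lambda(0)=p_\lambda(1)=0.$$
On the open set where the roots are simple, put $f_\lambda=N_{p_\lambda}$. Since $N_p'=pp''/(p')^2$, its critical points, counted with multiplicity, are the roots and the $c_i$.

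Label the zeros $c_i^*$ of $p_*''$. Exactly $q$ of them are critical points of $g_{f_*}$. The other $r=d-2-q$ are vertices. Let $M$ be the set of $\lambda$ such that:

- $f_\lambda$ is acf and realizes the tower of $f_*$ to level $m$;
- $g_{f_\lambda}$ is connected;
- $c_i$ is the vertex corresponding to $c_i^*$ if the latter is a vertex, and $c_i\in U_\varepsilon$ if $c_i^*\in U_\varepsilon$.

This set contains a centre. We verify the other hypotheses of Theorem B.

*Compactness.* By Lemma 1(a), any sequence in $M$ has a subsequence along which the maps converge, and then we may assume the $c_i$ converge. Every critical orbit consists of vertices of $\Delta_m$ or stays in the faces $Q_{n_0}(\varepsilon)$ with $\varepsilon\in\hat T$. So it lies in $\hat H_m\cup\{\infty\}$, and Lemma 1(b) gives (S).

By Lemmas 2 and 3(c), the graphs, polynomial-like maps and markings converge. Non-escape is a closed condition, so the limit lies in $M$. Thus $M$ is compact, and these objects vary continuously on it.

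*The family.* By Dugundji's extension theorem, extend the Riemann maps of the $V_\varepsilon$ continuously to a neighbourhood of $M$, as bounded holomorphic functions on a fixed disc larger than $\mathbb D$. Near $M$ they remain univalent on a slightly smaller disc.

Let $U_{\lambda,\varepsilon}$ be the component of $f_\lambda^{-k(\varepsilon)}(V_{\lambda,\sigma\varepsilon})$ containing the critical points assigned to $\varepsilon$. Near $M$, this defines a family $g_\lambda$ as in Section 7.

*The equations.* If $c_i^*$ is a vertex, let $k_i\ge0$ be least such that $f_*^{k_i}(c_i^*)$ is fixed. Put
$$E_i(\lambda)=p_\lambda\big(f_\lambda^{k_i}(c_i)\big)\qquad\text{or}\qquad E_i(\lambda)=1/f_\lambda^{k_i}(c_i),$$
according as that fixed point is a root or $\infty$. These $r$ functions are holomorphic near $M$ and vanish on $M$.

*Isolation.* Suppose $\lambda_j\to\lambda\in M$, where $E(\lambda_j)=0$ and $g_{\lambda_j}$ is connected. Each critical point of $f_{\lambda_j}$ either lands on a fixed point or returns forever to the domains $U_\varepsilon$, which stay away from the roots. So $f_{\lambda_j}$ is acf.

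If $f_\lambda^k(c_i)=\infty$, the equation $E_i=0$ gives the same relation for $\lambda_j$. So (S) holds. By Lemma 2, $f_{\lambda_j}$ realizes the tower of $f_*$ to level $m$ for large $j$, with the correct labels.

The domains of $g_{\lambda_j}$ and of $g_{f_{\lambda_j}}$ both converge to those of $g_\lambda$. The non-escaping set of $g_{\lambda_j}$ lies in a small neighbourhood of that of $g_\lambda$, hence in both domains. So $g_{f_{\lambda_j}}$ is connected, and $\lambda_j\in M$.

Thus, in a small enough neighbourhood, $M$ is exactly the set in Theorem B. That theorem and Lemma 4 give $f_n$. ∎

**Proof of Theorem A(2).** Take the maps $f_n$ of Proposition 6. By Lemmas 1(a) and 2, a subsequence converges to an acf map $f$.

We verify (S). Fix $k$. By (T4), there is $\ell\ge n_0$ such that $Q_\ell(F^k\varepsilon)$ is not incident with $\infty$ for any critical end $\varepsilon$. For $n\ge\ell+k$, every critical point of $f_n$ is a vertex of $\Delta_{n_0}$ or lies in $Q_{\ell+k}(\varepsilon)$ for a critical end $\varepsilon$. Its $k$-th image therefore lies in $\hat H_\ell(f_n)\cup\{\infty\}$. Lemma 1(b) gives (S).

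By Lemma 2, $f$ realizes $G$ to every level. The normalized isomorphisms are unique, hence compatible. So $f$ realizes $G$.

If $T\ne\emptyset$, the marked maps $g_{f_n}$ converge to $g_f$. Apply Step 1 of Section 7 to this sequence, with $R=2$. Integrating the undamped coefficients $\mu$ gives uniformly qc, normalized hybrid conjugacies to systems of monic polynomials. They respect markings, so by (Q4) each of these systems is $P$, translated to put a critical point at $0$ in each plane.

There are finitely many such translates. A subsequential limit is therefore a normalized qc conjugacy from $\hat g_f$ to one of them, and it respects markings. Lemma 4 with $n=\infty$ gives a realization of $G$ with straightening $P$. ∎

**Proof of Theorem A(3) and the bijection.** Two realizations of $G$ have the same Newton graphs. Their little Julia sets lie in the cycles of periodic critical ends, so both maps are non-renormalizable if $T=\emptyset$.

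Otherwise, equality of the straightenings gives a hybrid conjugacy that matches the little Julia sets in corresponding ends. It also matches their markings, which are drawn along corresponding paths of the graphs. So hybrid classes and combinatorial positions agree. In both cases (Q5) gives an affine conjugacy.

By part 1 and the equivariance of $\chi$, the assignment $f\mapsto(G,\chi(f))$ is well defined on the quotients. Part 2 makes it surjective, and part 3 makes it injective. ∎

**Proof of Corollary C.** The conditions are clearly necessary. Conversely, assume them. Critical vertices and critical points in the ends of $T$ have finite orbits.

Any other critical point eventually enters a periodic end $\varepsilon$ whose cycle has no critical end. By (T4), the argument for (2) applies to this cycle. For large $n$ and a large multiple $k$ of the period, $f^k:W_{n+k}(\varepsilon)\to W_n(\varepsilon)$ is conformal, with domain compactly contained in its range. By the Schwarz lemma, $\bigcap_nW_n(\varepsilon)$ is a single periodic point. So this critical orbit is finite too. ∎

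**Proof of Corollary D.** Let $p_0=z^{D+1}-Dz+D$, which has simple roots. The only critical point of $N_{p_0}$ other than the roots is $0$. It has local degree $D$, and $0\mapsto1\mapsto0$.

The tower of $N_{p_0}$ therefore has exactly one critical end, of degree $D$. This end has period $2$: period $1$ would give a polynomial-like restriction of $N_{p_0}$, and hence a fixed point off $\Delta$. So $\mathcal C(T)$ is the connectedness locus of degree $D$, and Theorem A(2) applies.

For sharpness, take a polynomial of degree $D$ with $D-1$ finite attracting fixed points whose multipliers are distinct and non-real. A Newton map $N_p$ with such a renormalization has at least $D-1$ attracting cycles besides the roots. Each attracts a zero of $p''$, so $\deg p\ge D+1$. ∎
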